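\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage[algo2e,ruled,vlined]{algorithm2e}

\DeclareMathOperator{\reach}{\sf Reach}
\DeclareMathOperator{\cn}{\sf cn}
\DeclareMathOperator{\icn}{\sf icn}
\DeclareMathOperator{\dw}{\sf dw}

\newtheorem{theorem}{\sffamily Theorem}
\newtheorem{proposition}[theorem]{\sffamily Proposition}
\newtheorem{definition}[theorem]{\sffamily Definition}

\title{A Polynomial Bound on the Cost of Monotonicity\\ in the DAG-Width Game}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The DAG-width of a digraph is the number of cops needed to capture a visible robber without ever giving territory back to him. Kreutzer and Ordyniak showed that fewer cops may suffice if this monotonicity requirement is dropped, and asked whether the monotone number is bounded by any function of the unrestricted one. Earlier work gives such a bound only for strategies that are already weakly monotone. In this paper, we answer the question for arbitrary strategies: if $k$ cops can capture the robber, then $O(k^4)$ cops can capture him monotonically. We follow nested sequences of strongly connected sets, enclose each in a set with few exits, and control the exits of the intersections of these enclosing sets. The proof also gives an obstruction that characterizes DAG-width up to a polynomial.
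\end{abstract}

\section{Introduction}
\label{sec:intro}

Searching games connect the structure of a graph with the resources needed to clear it. A team of cops occupies vertices, a robber runs along the edges, and a winning strategy for the cops can be read as a decomposition of the graph. This reading requires the strategy to be \emph{monotone}: the region available to the robber must never grow. For undirected graphs the requirement costs nothing \cite{BS91,ST93}, and this fact underlies the min-max theorems for path-width and tree-width.

The directed theory is less complete. Monotonicity costs at most one cop in the game for directed path-width \cite{Ba06}, and robber-monotonicity costs a constant factor in the game for directed tree-width, where the robber must stay in his strong component \cite{JRST01}. If the robber may follow arbitrary directed paths, then the monotone game defines \emph{DAG-width}, which was introduced in connection with parity games \cite{BDHKO12}. Kreutzer and Ordyniak \cite{KO11} found digraphs for which the ratio between the monotone and the unrestricted cop numbers approaches $4/3$. They asked whether the first number is bounded by a function of the second.

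The closest result that we know of is in \cite{AKKRS15,KKR14}. There, a strategy is called \emph{weakly monotone} if the robber never regains a vertex on which a cop was placed inside his strong component. It is shown that $k$ weakly monotone cops can be replaced by $O(k^2)$ monotone cops, and the general question is left open. For arbitrary strategies, balanced separators give $O(k\log n)$ monotone cops on a digraph with $n$ vertices (see \cite{Gr12,JRST01}). We are not aware of any earlier bound that is independent of $n$.

Our approach has a parallel in combinatorial dynamics. Dey, Mrozek and Slechta \cite{DMS21} study a sequence of systems whose Morse sets are strong components of digraphs. In place of one index pair for the whole system, as in \cite{DMS20}, they attach an index pair to every Morse set and follow each branch of Morse sets separately. They compare consecutive pairs by intersecting them, and they thicken the pairs so that the intersections behave well. A play of the game is also a sequence of systems, one for each position of the cops. Parts of our argument resemble these three steps, but we measure an index pair by the size of its exit set and make no use of homology.

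In this paper, we prove that if $k$ cops capture the robber by any strategy, then the DAG-width is at most $2210k^4$ (Theorem~\ref{thm:main}). The same bound holds if $k$ cops capture an invisible, inert robber. In Section~\ref{sec:rank}, we extract a ranked family of index pairs from the failure of the robber to escape. In Section~\ref{sec:track}, we track old cop positions along a branch of Morse sets. The main new step is in Section~\ref{sec:order}, which converts the ranking into a linear order with small cuts. Sections~\ref{sec:thick} and~\ref{sec:strategy} convert the order into a monotone strategy. These two sections play the role of the quadratic theorem of \cite{AKKRS15,KKR14} and incur the same loss, but we give a direct proof, so that the argument is self-contained.

\section{Preliminaries}
\label{sec:prelim}

We first fix notation for digraphs and recall the two games. Throughout, $G=(V,E)$ is a finite, nonempty digraph and $k\ge 1$ is an integer.

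\subsection{Digraphs and Index Pairs}

Paths are directed and may consist of a single vertex. A \emph{path in} $A\subseteq V$ has all of its vertices in $A$. We write $\reach_A(B)$ for the set of ends of paths in $A$ that start in $B$. A nonempty set $T$ is \emph{strong} if each of its vertices has a path in $T$ to each of the others. The \emph{components} of $A$ are its maximal strong subsets. They correspond to the minimal Morse sets of \cite{DMS21}. A path in $A$ whose ends lie in one component of $A$ stays in that component.

\begin{definition}[Exit Set]
The \emph{exit set} $\partial R$ of $R\subseteq V$ consists of the vertices outside $R$ that are out-neighbors of vertices in $R$.
\end{definition}

A path that starts in $R$ and avoids $\partial R$ stays in $R$. In this sense, $(R\cup\partial R,\partial R)$ is an index pair. In particular, a strong set that meets $R$ and avoids $\partial R$ is contained in $R$. Intersections of such pairs obey the following standard inequality.

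\begin{proposition}
\label{prop:submod}
For all $R,R'\subseteq V$, we have $|\partial(R\cap R')|+|\partial(R\cup R')|\le|\partial R|+|\partial R'|$.
\end{proposition}
\begin{proof}
Let $\Gamma(R)=R\cup\partial R$. Then $\Gamma(R\cup R')=\Gamma(R)\cup\Gamma(R')$ and $\Gamma(R\cap R')\subseteq\Gamma(R)\cap\Gamma(R')$. Count the vertices and subtract $|R\cap R'|+|R\cup R'|=|R|+|R'|$.
\end{proof}

\subsection{Searching Games}

\begin{definition}[Cops and Robber Game]
A position is a pair $(X,r)$ with $X\subseteq V$ and $r\in V\setminus X$. Initially $X=\emptyset$ and the robber chooses $r$. In each round, the cops announce a set $X'$ with $|X'|\le k$. The robber chooses $r'\in\reach_{V\setminus(X\cap X')}(r)\setminus X'$, and the new position is $(X',r')$. The cops win if he has no choice, and they lose every infinite play. The robber's \emph{territory} is $\reach_{V\setminus X}(r)$. A strategy is \emph{monotone} if the territory never gains a vertex.
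\end{definition}

The \emph{cop number} $\cn(G)$ is the least $k$ for which the cops have a winning strategy. We use the following characterization as the definition of the DAG-width $\dw(G)$.

\begin{theorem}[\cite{BDHKO12}]
The DAG-width of $G$ is the least $k$ for which the cops have a monotone winning strategy.
\end{theorem}

There are finitely many positions, and monotonicity is a condition on single rounds. Hence, it makes no difference whether strategies may use the history of the play.

In the \emph{inert game} of \cite{HK08}, the robber is invisible and moves only when a cop is about to land on him. The cops choose sets $\emptyset=X_0,X_1,\ldots$ of size at most $k$. The contaminated sets are $I_0=V$ and
\[
I_{t+1}=\bigl(I_t\cup\reach_{V\setminus(X_t\cap X_{t+1})}(I_t\cap X_{t+1})\bigr)\setminus X_{t+1}.
\]
We let $\icn(G)$ denote the least $k$ for which the cops can make some $I_t$ empty. No monotonicity is required here.

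\section{Ranked Index Pairs}
\label{sec:rank}

We begin by replacing the games with a static structure. The following is a simple certificate that the robber can escape.

\begin{definition}[Refuge]
A \emph{refuge of order $k$} is a nonempty family $\mathcal H$ of strong sets with the following property. Whenever $H\in\mathcal H$, $Y\subseteq Z\subseteq V$, $|Z|\le k$ and $Y\cap H=\emptyset$, some member of $\mathcal H$ is contained in $\reach_{V\setminus Y}(H)\setminus Z$.
\end{definition}

\begin{proposition}
\label{prop:refuge}
If $G$ has a refuge of order $k$, then $\cn(G)>k$ and $\icn(G)>k$.
\end{proposition}
\begin{proof}
In the visible game, the robber stays in a member $H$ that is disjoint from $X$. When $X'$ is announced, the definition with $Y=X\cap X'$ and $Z=X'$ gives him a new such member.

In the inert game, we show that every $I_t$ contains a member. Let $H\subseteq I_t$, so that $H\cap X_t=\emptyset$. If $X_{t+1}$ misses $H$, then $H\subseteq I_{t+1}$. Otherwise, since $H$ is strong, $I_{t+1}$ contains $\reach_{V\setminus(X_t\cap X_{t+1})}(H)\setminus X_{t+1}$, and this set contains a member.
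\end{proof}

If there is no refuge, then the strong sets can be ranked by how hard they are to clear.

\begin{definition}[Ranking]
A \emph{ranking of order $k$} is a finite family of \emph{entries} $(R,Z,t)$, where $\partial R\subseteq Z\subseteq V$, $|Z|\le k$ and $t$ is an integer, such that:
\begin{enumerate}
\item Every strong set $T$ is contained in $R$ for some entry. The \emph{rank} $\rho(T)$ is the least $t$ among these entries.
\item If $(R,Z,t)$ is an entry and $T\subseteq R\setminus Z$ is strong, then $\rho(T)<t$.
\end{enumerate}
\end{definition}

Note that $T\subseteq T'$ implies $\rho(T)\le\rho(T')$.

\begin{proposition}
\label{prop:ranking}
If $G$ has no refuge of order $k$, then it has a ranking of order $k$.
\end{proposition}
\begin{proof}
Let $\mathcal H_0$ be the family of all strong sets. If $\mathcal H_t$ is nonempty, then it is not a refuge, so some $H\in\mathcal H_t$ and some $Y\subseteq Z$ violate the definition. Let $R=\reach_{V\setminus Y}(H)$, create the entry $(R,Z,t)$, and let $\mathcal H_{t+1}=\mathcal H_t\setminus\{H\}$. We have $H\subseteq R$ and $\partial R\subseteq Y\subseteq Z$. Every strong set is eventually removed, and its rank is at most the time of its removal. A strong subset of $R\setminus Z$ is not in $\mathcal H_t$, so its rank is less than $t$.
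\end{proof}

For the rest of this section and the next, we fix a ranking of order $k$. The next proposition is immediate from the definition and from $\partial R\subseteq Z$.

\begin{proposition}
\label{prop:closure}
Let $(R,Z,t)$ be an entry, and let $T$ be a strong set that is disjoint from $Z$. If a path that avoids $Z$ leads from $R\cup Z$ to $T$, then $T\subseteq R\setminus Z$ and $\rho(T)<t$.
\end{proposition}

\begin{proposition}
\label{prop:hit}
If a family of strong sets does not have $m+1$ pairwise disjoint members, then some set of at most $mk$ vertices meets all of its members.
\end{proposition}
\begin{proof}
We use induction on $m$. There is nothing to prove for the empty family, which covers $m=0$. Let $T$ be a member of least rank, and choose an entry $(R,Z,\rho(T))$ with $T\subseteq R$. A member that meets $T$ and avoids $Z$ would have smaller rank by Proposition~\ref{prop:closure}. Hence, the members that avoid $Z$ are disjoint from $T$, and there are no $m$ pairwise disjoint ones among them. Apply the induction hypothesis to these members, and add $Z$.
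\end{proof}

\section{Tracking Morse Sets}
\label{sec:track}

A naive way to make a strategy monotone is to keep every cop in place for as long as the robber can reach him. The territory is then contained in the intersection of all the sets $R$ used so far. The difficulty is that old cops may lie inside the current $R$, and each of them may add a vertex to the exit set. To count them, we represent old cops by tokens and follow the tokens along a nested sequence of strong sets.

Let $U$ be a strong set carrying finitely many \emph{tokens}. Each token is located at a vertex of $U$, and several tokens may share a vertex.

\begin{definition}[Trapping, Heavy Set]
A strong set $T\subseteq U$ \emph{traps} a vertex $e\in U$ (in $U$) if there is an entry $(R,Z,t)$ with
\[
t\le\rho(T),\qquad e\in R\cup Z,\qquad Z\cap U\subseteq T.
\]
It traps a token if it traps its location. It is \emph{heavy} if it traps more than half of the tokens.
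\end{definition}

\begin{proposition}
\label{prop:escape}
If there is a path in $U\setminus T$ from $e$ to a strong set $T'\subseteq U\setminus T$ with $\rho(T')\ge\rho(T)$, then $T$ does not trap $e$.
\end{proposition}
\begin{proof}
Suppose that the entry $(R,Z,t)$ shows that $T$ traps $e$. Both the path and $T'$ avoid $Z$. Proposition~\ref{prop:closure} gives $\rho(T')<t\le\rho(T)$, a contradiction.
\end{proof}

The key observation is that disjoint heavy sets are arranged in a row, in order of rank, and that each of them contains a small cut.

\begin{proposition}
\label{prop:row}
Let $T,T'\subseteq U$ be disjoint heavy sets with $\rho(T)\le\rho(T')$. Then $\rho(T)<\rho(T')$. Moreover, some set of at most $k$ vertices of $T'$ meets every path in $U$ from $T$ to a strong set $T''\subseteq U\setminus T'$ with $\rho(T'')\ge\rho(T')$.
\end{proposition}
\begin{proof}
The two sets trap a common token, located at $e$. Let $(R,Z,t)$ be an entry showing that $T'$ traps $e$. Take a path in $U$ from $e$ to $T\cup T'$ that meets this set only in its last vertex. By Proposition~\ref{prop:escape}, applied to $T$, the path does not end in $T'$. Hence, it ends in $T$, and both the path and $T$ avoid $Z$. By Proposition~\ref{prop:closure}, $T\subseteq R$ and $\rho(T)<t\le\rho(T')$.

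Any set $T''$ as in the statement avoids $Z$ and has rank at least $t$. By Proposition~\ref{prop:closure} again, every path in $U$ from $T$ to $T''$ meets $Z\cap U\subseteq T'$.
\end{proof}

\begin{proposition}
\label{prop:cut}
Let $T_1,T_2\subseteq U$ be disjoint heavy sets with $\rho(T_1)<\rho(T_2)$, and let $T_3\subseteq U\setminus T_2$ be a strong set with $\rho(T_3)\ge\rho(T_2)$. There is a partition of $U$ into sets $Q$, $S$ and $F$ such that:
\begin{enumerate}
\item $\emptyset\ne S\subseteq T_2$, $|S|\le k$, $T_1\subseteq Q$ and $T_3\subseteq F$.
\item $F$ is the set of vertices that have a path to $T_3$ in $U\setminus S$. In particular, $\partial Q\cap U\subseteq S$.
\item Every vertex of $U\setminus Q$ has a path to $T_3$ in $U\setminus Q$.
\item Every heavy subset of $F$ has rank greater than $\rho(T_1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:row}, some subset of $T_2$ of size at most $k$ meets all paths in $U$ from $T_1$ to $T_3$. Let $S$ be a minimal subset of it with this property. It is nonempty because $U$ is strong. Define $F$ by the second statement, and let $Q=U\setminus(S\cup F)$. The first two statements follow.

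By minimality, each $s\in S$ lies on a path in $U$ from $T_1$ to $T_3$ that meets $S$ only in $s$. After $s$, this path runs in $F$. This proves the third statement.

Finally, suppose that $T\subseteq F$ is heavy and $\rho(T)\le\rho(T_1)$. Then $T$ is disjoint from $T_1$. Proposition~\ref{prop:row}, applied to $T$ and $T_1$, shows that every path in $U$ from $T$ to $T_3$ meets $T_1$. But there is such a path in $F$, a contradiction.
\end{proof}

\begin{figure}[htbp]
\centering
\begin{tikzpicture}
\draw (0,0) rectangle (10,2.2);
\draw[fill=black!12] (4.6,0) rectangle (5.4,2.2);
\draw (1.7,1.1) ellipse (0.9 and 0.6);
\draw (5,1.1) ellipse (1.4 and 0.9);
\draw (8.3,1.1) ellipse (0.9 and 0.6);
\node at (1.7,1.1) {$T_1$};
\node at (4.1,1.1) {$T_2$};
\node at (8.3,1.1) {$T_3$};
\draw[->] (2.65,1.1) -- (3.55,1.1);
\draw[->] (6.45,1.1) -- (7.35,1.1);
\node at (2.3,-0.35) {$Q$};
\node at (5,-0.35) {$S$};
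\node at (7.7,-0.35) {$F$};
\end{tikzpicture}
\caption{The partition in Proposition~\ref{prop:cut}. Edges may run freely from $F$ to $Q$, but every path in $U$ from $Q$ to $F$ crosses $S$, which lies inside $T_2$. Every vertex outside $Q$ can reach $T_3$ without entering $Q$.}
\label{fig:cut}
\end{figure}

Figure~\ref{fig:cut} depicts this partition. We now describe how tokens are born, move and die.

\begin{definition}[Ledger]
A \emph{ledger} for a strong set $U$ consists of strong sets $U_0\supseteq\cdots\supseteq U_m=U$ and sets $N_l\subseteq U_l\setminus U_{l+1}$ for $l<m$. The vertices of the sets $N_l$ are \emph{charged}. The set $U_0$ inherits no tokens. At stage $l$, we do the following:
\begin{enumerate}
\item Add a token at each vertex of $N_l$ to the tokens inherited by $U_l$.
\item Delete the tokens that $U_{l+1}$ does not trap in $U_l$.
\item Move each remaining token along some path in $U_l$ until it first lies in $U_{l+1}$. These are the tokens inherited by $U_{l+1}$.
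\end{enumerate}
The ledger has \emph{capacity $b$} if every $U_l$ inherits at most $b$ tokens and every $N_l$ has size at most $b/2$.
\end{definition}

When $U$ has a ledger, the word heavy refers to the tokens inherited by $U$.

\begin{proposition}
\label{prop:extend}
Let $U$ have a ledger of capacity $b$. Let $U'\subseteq U$ be strong, and let $N\subseteq U\setminus U'$ satisfy $|N|\le b/2$. If $U'$ is not heavy, or if $U'$ traps no vertex of $N$, then appending $N$ and $U'$ gives a ledger of capacity $b$ for $U'$.
\end{proposition}
\begin{proof}
In the first case, $U'$ inherits at most $b/2$ old tokens and at most $b/2$ new ones. In the second case, it inherits at most $b$ old tokens and no new ones.
\end{proof}

\begin{proposition}
\label{prop:count}
Let $U$ have a ledger of capacity $b$, and let $(R,Z,\rho(U))$ be an entry with $U\subseteq R$. Then $R$ contains fewer than $3bk/2$ charged vertices.
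\end{proposition}
\begin{proof}
Call stage $l$ \emph{marked} if $Z$ meets $U_l\setminus U_{l+1}$. The set $Z$ meets $U$, since otherwise $\rho(U)<\rho(U)$. Hence, at most $k-1$ stages are marked.

Consider an unmarked stage $l$ and a token located in $R\cup Z$. We have $Z\cap U_l\subseteq U_{l+1}$ and $\rho(U)\le\rho(U_{l+1})$, so $U_{l+1}$ traps the token. All but the last vertex of the path along which it moves lie in $U_l\setminus U_{l+1}$, and so they avoid $Z$. Therefore, the token survives and is again located in $R\cup Z$.

It follows that the token of a charged vertex in $R$ is present at a marked stage or is inherited by $U$. At most $3b/2$ tokens are present at any stage. The number of such vertices is thus at most $(k-1)3b/2+b<3bk/2$.
\end{proof}

\section{Vertex Orders}
\label{sec:order}

In this section, we split every strong set into smaller ones while keeping the capacity of the ledgers fixed. A balanced separator for the tokens, as in the construction of tree decompositions \cite{JRST01}, would be enough for this. However, heavy sets may form an arbitrarily long row, and then no small set destroys all of them. We cut such a row near its end of high rank, where the new vertices cannot be trapped by the part that remains.

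\begin{proposition}
\label{prop:split}
Fix a ranking of order $k$, and let $U$ be a strong set carrying tokens. There is a nonempty set $S\subseteq U$ with $|S|\le 3k$ such that no heavy component of $U\setminus S$ traps a vertex of $S$.
\end{proposition}
\begin{proof}
Suppose first that $U$ does not contain three pairwise disjoint heavy sets. By Proposition~\ref{prop:hit}, at most $2k$ vertices of $U$ meet all heavy sets. Let $S$ consist of these vertices and one arbitrary vertex of $U$. Then no component of $U\setminus S$ is heavy.

Otherwise, choose pairwise disjoint heavy sets $T_1,T_2,T_3$ whose least rank is as large as possible. By Proposition~\ref{prop:row}, we may assume that $\rho(T_1)<\rho(T_2)<\rho(T_3)$. Let $Q,S_1,F$ be the partition given by Proposition~\ref{prop:cut}. All heavy subsets of $F$ have rank greater than $\rho(T_1)$, so no three of them are pairwise disjoint. Hence, some $S_2\subseteq F$ with $|S_2|\le 2k$ meets all of them. Let $S=S_1\cup S_2$.

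Let $U'$ be a heavy component of $U\setminus S$. It avoids $S_1$, so it lies in $Q$ or in $F$. It avoids $S_2$, so it lies in $Q$. In particular, $U'$ is disjoint from $T_3$.

We claim that $\rho(U')\le\rho(T_3)$. If not, then Proposition~\ref{prop:row}, applied to $T_2$ and $T_3$, shows that every path in $U$ from $T_2$ to $U'$ meets $T_3$. This includes paths with one vertex, so $U'\cap T_2=\emptyset$. But then $T_2,T_3,U'$ are pairwise disjoint heavy sets of rank greater than $\rho(T_1)$, contrary to our choice.

Every vertex of $S$ has a path to $T_3$ that avoids $Q$, and hence avoids $U'$. By Proposition~\ref{prop:escape}, $U'$ traps no vertex of $S$.
\end{proof}

\begin{theorem}
\label{thm:order}
If $G$ has a ranking of order $k$, then $V$ has a linear order with the following property. Every strong set $H$ is contained in a set $B$ with $\max B=\max H$ and $|\partial B|<13k^2$.
\end{theorem}
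\begin{proof}
We build a forest of strong sets, each with a ledger of capacity $6k$. The roots are the components of $V$, with ledgers of length $m=0$. For a node $U$, let $S(U)$ be given by Proposition~\ref{prop:split}, and let the children of $U$ be the components of $U\setminus S(U)$. Proposition~\ref{prop:extend}, with $N=S(U)$, gives them their ledgers. The construction ends because $S(U)\neq\emptyset$, and the sets $S(U)$ partition $V$. The set $A(U)$ of charged vertices in the ledger of $U$ is the union of the sets $S(\cdot)$ over the proper ancestors of $U$. By induction, $U$ is a component of $V\setminus A(U)$.

We regard the roots as siblings. Order each family of siblings so that no edge leads from an earlier sibling to a later one. Inside a node $U$, list the vertices of its children first, recursively and in this order, and then list $S(U)$. This defines the linear order. Each node is an interval, and $A(U)$ comes after $U$.

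Let $u\to y$ be an edge with $u\le\max U<y$. We claim that $y\in A(U)$. Otherwise, $y$ lies in a later sibling of $U$ or of an ancestor of $U$. The vertex $u$ lies in $U$, or in an earlier sibling of $U$ or of an ancestor of $U$. At the level where the two vertices are first separated, the edge leads from an earlier sibling to a later one, a contradiction.

Now let $H$ be strong, let $v=\max H$, and let $U$ be the node with $v\in S(U)$. The set $H$ avoids $A(U)$ and meets $U$, so $H\subseteq U$. Choose an entry $(R,Z,\rho(U))$ with $U\subseteq R$, and let $B=\{u\in R : u\le v\}$. Then $H\subseteq B$ and $\max B=v$. The vertices after $v$ and up to $\max U$ lie in $S(U)$, so the claim gives
\[
\partial B\subseteq Z\cup(R\cap A(U))\cup S(U).
\]
By Proposition~\ref{prop:count}, $|R\cap A(U)|<9k^2$. Hence, $|\partial B|<k+9k^2+3k\le 13k^2$.
\end{proof}

\section{Thickening and Sweeping}
\label{sec:thick}

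From now on, we fix an order as in Theorem~\ref{thm:order}, identify $V$ with $\{1,\ldots,n\}$, and write $\kappa=13k^2$. The sets $B$ in the theorem are unrelated to each other, and their intersections may have large exit sets. To correct this, we thicken the components to sets with minimum exit sets before we intersect. This is the usual submodularity argument \cite{BS91}, and the thickened sets are analogous to the minimal blockers of \cite{KKR14}.

\begin{proposition}
\label{prop:hull}
One can assign a set $C(H)$ to every strong set $H$ such that:
\begin{enumerate}
\item $H\subseteq C(H)$ and $\max C(H)=\max H$.
\item $|\partial C(H)|<\kappa$.
\item If $H'\subseteq C(H)$ is strong, then $C(H')\subseteq C(H)$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $v\in V$, let $H_v$ be the component of $\{1,\ldots,v\}$ that contains $v$. Among the sets between $H_v$ and $\{1,\ldots,v\}$, let $C_v$ have the smallest exit set. Then $|\partial C_v|<\kappa$. For any $B\subseteq\{1,\ldots,v\}$, minimality gives $|\partial(B\cup C_v)|\ge|\partial C_v|$. By Proposition~\ref{prop:submod},
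\begin{equation}
|\partial(B\cap C_v)|\le|\partial B|.
\label{eqn:safe}
\end{equation}
Let $C(H)$ be the intersection of all the sets $C_v$ that contain $H$. One of them is $C_{\max H}$, and all of them have $v\ge\max H$. Starting with $C_{\max H}$ and applying (\ref{eqn:safe}) to the others in turn, we obtain the first two statements. For the third, every $C_v$ that contains $H$ also contains $H'$.
\end{proof}

The entries $(C(H),\,\partial C(H)\cup\{\max H\},\,\max H)$ form a ranking of order $\kappa$, with $\rho(T)=\max T$. \emph{For the rest of the paper, ranks, trapping and ledgers refer to this ranking.} Its advantage is that the single vertex $\max W$ has the highest rank among the strong subsets of a strong set $W$. We use this vertex as a fixed target, and we cut a row of heavy sets into slices. The set $O$ below is the region where cops will be allowed to land.

\begin{proposition}
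\label{prop:sweep}
Let $W$ be a strong set carrying tokens, let $z=\max W$, and let $O\subseteq W$. There are sets $W=Q_0\supsetneq Q_1\supsetneq\cdots\supsetneq Q_p=\emptyset$ and $M_j\subseteq O\cap(Q_j\setminus Q_{j+1})$ such that, for every $j<p$:
\begin{enumerate}
\item $|M_j|\le 2\kappa+1$, and $\partial Q_{j+1}\cap W$ is a subset of $M_j$ of size at most $\kappa$.
\item Every vertex of $W\setminus Q_{j+1}$ has a path to $z$ in $W\setminus Q_{j+1}$, and $z\notin Q_{j+1}$.
\item $M_j$ meets every heavy subset of $O\cap(Q_j\setminus Q_{j+1})$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $Q_j\ne\emptyset$ has been constructed. Let $\mathcal H_j$ be the family of heavy subsets of $(O\cap Q_j)\setminus\{z\}$. We always put $z$ into $M_j$ if $z\in O\cap Q_j$.

If no two members of $\mathcal H_j$ are disjoint, then Proposition~\ref{prop:hit} gives at most $\kappa$ vertices of $O\cap Q_j$ that meet all members. We add them to $M_j$ and let $Q_{j+1}=\emptyset$. The three statements hold.

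Otherwise, choose disjoint $T_1,T_2\in\mathcal H_j$ with $\rho(T_1)<\rho(T_2)$ and with $\rho(T_1)$ as large as possible. Apply Proposition~\ref{prop:cut} in $W$ with $T_3=\{z\}$, and write the partition as $Q_{j+1},S,F$. The second statement holds. Every vertex of $W\setminus Q_j$ has a path to $z$ that avoids $Q_j$, and hence avoids $S\subseteq T_2\subseteq Q_j$. Therefore, $W\setminus Q_j\subseteq F$, and $Q_{j+1}\subseteq Q_j\setminus S\subsetneq Q_j$.

The members of $\mathcal H_j$ that lie in $F$ have rank greater than $\rho(T_1)$, so no two of them are disjoint. Hence, at most $\kappa$ vertices of $O\cap Q_j\cap F$ meet all of them. We add these vertices and $S$ to $M_j$. The first statement follows. For the third, a heavy subset of $O\cap(Q_j\setminus Q_{j+1})$ that avoids $S$ and $z$ is a member of $\mathcal H_j$ that lies in $F$.
\end{proof}

\section{Monotone Strategies}
\label{sec:strategy}

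We describe the strategy by saying which set $M$ the cops \emph{name} in each round. Let $P$ be the set of all vertices named so far, and let $D=\reach_{V\setminus P}(r)$, where $r$ is the robber's vertex. When $M$ is named, the cops announce
\[
X'=\partial D\cup(M\cap D).
\]
By induction, the current cop set contains $\partial D$ and avoids $D$. Hence, $D$ is the territory, the robber can move only inside $D$, and the play is monotone. The round uses at most $|\partial D|+|M|$ cops. Our task is to keep $\partial D$ small.

For a strong set $H$ that avoids $P$, let
\[
C_P(H)=\reach_{C(H)\setminus P}(H).
\]
We say that the vertices of $\partial C_P(H)\cap C(H)$ are \emph{exposed to $H$}. They belong to $P$, and all other vertices of $\partial C_P(H)$ belong to $\partial C(H)$. By Proposition~\ref{prop:hull}, for strong $H'$,
\begin{equation}
H'\subseteq C_P(H)\quad\text{implies}\quad C_P(H')\subseteq C_P(H).
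\label{eqn:nest}
\end{equation}

\begin{definition}[Checkpoint]
A position is a \emph{checkpoint} if $|\partial D|\le 12\kappa^2+5\kappa$, and every component $U$ of $D$ has a ledger of capacity $8\kappa$ that charges all vertices exposed to strong subsets of $U$.
\end{definition}

The initial position is a checkpoint, because $P=\emptyset$. Fix a checkpoint with named set $P_0$ and territory $D_0$. For the rest of this section, \emph{component} means component of $D_0$ unless we say otherwise. We number the components so that every edge between two of them leads to the higher one. By Proposition~\ref{prop:count}, every component $U$ satisfies
\begin{equation}
|\partial C_{P_0}(U)|\le 12\kappa^2+\kappa.
\label{eqn:guard}
\end{equation}

The cops would like to occupy the exit set of $C=C_{P_0}(U)$, where $U$ is the robber's component. While they land, the robber may run past them into another component, in which they are then an obstacle. For this reason, they sweep each such component before landing in it, and they never land inside $C$. The device of omitting placements inside a protected region is taken from \cite{PR11}. Algorithm~\ref{alg:phase} gives the procedure, which we call a \emph{phase}. We call each pass through its main loop an \emph{attempt}.

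\begin{algorithm2e}
\SetAlgoLined
\KwIn{A checkpoint with named set $P_0$, territory $D_0$ and ledgers}
\KwOut{A new checkpoint, unless the robber is captured}
name the largest vertex of the robber's component\;
\Repeat{an attempt ends without being abandoned}{
  $U\gets$ the robber's component\;
  $C\gets C_{P_0}(U)$ and $Y\gets\partial C\setminus P_0$\;
  \For{each component $W$ that meets $Y$, from lowest to highest}{
    obtain $Q_j$ and $M_j$ from Proposition~\ref{prop:sweep} with $O=W\setminus(C\cup Y)$\;
    \For{$j=0,\ldots,p-1$}{
      name $M_j^+=M_j\cup\bigl(Y\cap(Q_j\setminus Q_{j+1})\bigr)$\;
      \If{the robber is now outside $C$}{abandon this attempt}
    }
  }
}
\caption{\texttt{Phase}}
\label{alg:phase}
\end{algorithm2e}

In an attempt, we have $C\cup Y\subseteq D_0$ and $Y\subseteq\partial C(U)$. Hence, $|Y|<\kappa$ and $|M_j^+|\le 3\kappa$. Every vertex named in the attempt lies outside $C$, in a component higher than $U$. The following definition records what remains from earlier attempts.

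\begin{definition}[Prepared Position]
\label{def:prepared}
A position in a phase is \emph{prepared} for a component $U$, with a set $N\subseteq U\cap P$, if the robber is in $U$ and the following hold:
\begin{enumerate}
\item No vertex named in this phase lies in a component higher than $U$.
\item $|N|\le 4\kappa$ and $\partial D\subseteq\partial D_0\cup N$.
\item For every strong set $T\subseteq D\cap U$, one of the following holds: (a) $T$ is not heavy in $U$; (b) $T$ traps no vertex of $N$ in $U$; (c) $N\cap C_{P_0}(H)=\emptyset$ for every strong $H\subseteq T$.
\end{enumerate}
\end{definition}

If the robber is in a component higher than all vertices named in the phase, then he cannot reach those vertices, and the position is prepared with $N=\emptyset$. Now consider the first round of a phase, in which $z=\max U$ is named. If the robber leaves $U$, then this observation applies. If he stays, then the position is prepared with $N=\{z\}$, since (b) holds by Proposition~\ref{prop:escape}. Thus, the first attempt starts from a prepared position.

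\begin{proposition}
\label{prop:attempt}
Suppose that an attempt starts from a position that is prepared for $U$ with $N$. Then each of its rounds uses at most $12\kappa^2+14\kappa$ cops. If the attempt is abandoned, then the resulting position is prepared for a component higher than $U$.
\end{proposition}
\begin{proof}
Consider the moment before $M_j^+$ is named in the component $W$. The robber is in $C$. No named vertex lies in $Q_j$ or in a component higher than $W$. All of $\partial Q_j\cap W$ has been named, and every unnamed vertex of $Y$ lies in $Q_j$ or in a component higher than $W$.

Take a path from the robber to a vertex $v\in D_0\setminus C$ such that all vertices before $v$ avoid $P$. We claim that
\begin{equation}
v\in(Y\cap P)\cup Q_j\cup(\partial Q_j\cap W),\quad\text{or $v$ lies in a component higher than $W$.}
\label{eqn:where}
\end{equation}
Let $y$ be the vertex that follows the last vertex of the path in $C$. Then $y\in Y$. If $y\in P$, then $y=v$. Otherwise, $y$ lies in $Q_j$ or in a higher component. If $v$ does not lie in a higher component, then $y\in Q_j$, and the path from $y$ to $v$ runs in $W$. It cannot continue past a vertex of $\partial Q_j\cap W$. This proves the claim.

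A vertex of $\partial D$ that was named before the attempt lies in $\partial D_0\cup N$, because the territory only shrinks. A vertex of $\partial D$ that was named during the attempt lies outside $C$, so (\ref{eqn:where}) applies to it. Hence,
\[
\partial D\subseteq\partial D_0\cup N\cup Y\cup(\partial Q_j\cap W).
\]
Including $M_j^+$, the round uses at most $(12\kappa^2+5\kappa)+4\kappa+\kappa+\kappa+3\kappa$ cops.

Now suppose that the robber moves outside $C$ in this round. By (\ref{eqn:where}), he lands in $Q_j$ or in a component higher than $W$. In the latter case, the position is prepared with the empty set. So suppose that he lands in $Q_j$, and let
\[
N'=(\partial Q_j\cap W)\cup M_j^+.
\]
Then $|N'|\le 4\kappa$, and $N'$ is disjoint from $C$ and from $Q_{j+1}$. The new territory $D'$ avoids the components lower than $W$, and $D'\cap W\subseteq Q_j\setminus M_j^+$. A vertex of $\partial D'$ that was named in this phase must therefore lie in $W$ and be an out-neighbor of a vertex of $Q_j$. It belongs to $N'$, since the only named vertices in $Q_j$ are those of $M_j^+$. This proves the first two conditions of Definition~\ref{def:prepared} for $W$ and $N'$.

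For the third condition, let $T\subseteq D'\cap W$ be strong. It avoids $\partial Q_{j+1}\cap W\subseteq M_j$, so it lies in $Q_{j+1}$ or in $Q_j\setminus Q_{j+1}$. If $T\subseteq Q_{j+1}$, then every vertex of $N'$ has a path in $W\setminus T$ to $\max W$, and (b) holds by Proposition~\ref{prop:escape}.

If $T\subseteq Q_j\setminus Q_{j+1}$, then $T$ avoids $Y$, and hence it avoids $\partial C$. So either $T\subseteq C$ or $T\subseteq O$. In the first case, (c) holds by (\ref{eqn:nest}), because $N'\cap C=\emptyset$. In the second case, (a) holds, because $T$ avoids $M_j$.
\end{proof}

\begin{proposition}
\label{prop:success}
If an attempt starts from a prepared position and is not abandoned, then it ends at a checkpoint or with the capture of the robber.
\end{proposition}
\begin{proof}
Let the starting position be prepared for $U$ with $N$, and suppose that the robber is not captured. At the end, he is in $C$, and all of $\partial C$ has been named. Hence, $D\subseteq C$. A vertex of $\partial D\cap C$ is not in $P_0$ and was not named during the attempt, so it belongs to $N$. Therefore,
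\begin{equation}
\partial D\cap C\subseteq N\qquad\text{and}\qquad\partial D\subseteq\partial C\cup N.
\label{eqn:final}
\end{equation}
By (\ref{eqn:guard}), $|\partial D|\le 12\kappa^2+5\kappa$.

Let $U'$ be a component of the new territory $D$, and let $U^*$ be the component of $D_0$ that contains it. Let $H\subseteq U'$ be strong, and let $y$ be exposed to $H$ in the new position. Note that $C_P(H)\subseteq C_{P_0}(H)\cap D$. If $y\in P_0$, then $y$ was exposed to $H$ at the old checkpoint, so the ledger of $U^*$ charges it. If $y\notin P_0$, then $y\in C_{P_0}(H)\subseteq C$ by (\ref{eqn:nest}), and $y\in\partial D$. By (\ref{eqn:final}), we then have
\[
y\in N\cap C_{P_0}(H).
\]
In this case $H$ has a path to $U$ in $D_0$. Since $H\subseteq C$ is also reachable from $U$ in $D_0$, we get $U^*=U$.

If $U^*\ne U$, or if $U^*=U$ and $U'$ satisfies (c), then there is no exposed vertex of the second kind. We extend the ledger of $U^*$ to $U'$ without charging anything. Otherwise, $U^*=U$ and $U'$ satisfies (a) or (b), and we extend the ledger to $U'$ by charging $N$. In both cases, Proposition~\ref{prop:extend} shows that the capacity remains $8\kappa$, and all exposed vertices are charged.
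\end{proof}

\begin{theorem}
\label{thm:main}
If $G$ has no refuge of order $k$, then $\dw(G)\le 2210k^4$. Consequently, every digraph $G$ satisfies
\[
\cn(G)\le\dw(G)\le 2210\,\cn(G)^4\qquad\text{and}\qquad\dw(G)\le 2210\,\icn(G)^4.
\]
\end{theorem}
\begin{proof}
Proposition~\ref{prop:ranking} and Theorem~\ref{thm:order} give the order used in Sections~\ref{sec:thick} and~\ref{sec:strategy}, with $\kappa=13k^2$. The cops run Algorithm~\ref{alg:phase} repeatedly. By Proposition~\ref{prop:attempt}, successive attempts concern higher and higher components, so each phase ends. By Proposition~\ref{prop:success}, it ends at a checkpoint or with a capture. The first round of each phase removes a vertex from the territory, so the robber is eventually captured. The play is monotone, and the number of cops never exceeds
\[
12\kappa^2+14\kappa=2028k^4+182k^2\le 2210k^4.
\]
By Proposition~\ref{prop:refuge}, there is no refuge of order $\cn(G)$ and none of order $\icn(G)$. This gives the two upper bounds, and $\cn(G)\le\dw(G)$ holds by definition.
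\end{proof}

In particular, refuges characterize DAG-width up to a polynomial. A refuge of order $k$ forces $\dw(G)>k$, and every digraph with $\dw(G)>2210k^4$ has a refuge of order $k$.

\section{Conclusion}

We have shown that the cost of monotonicity in the DAG-width game is polynomial, but its true growth remains unknown. The examples of \cite{KO11} give only a linear lower bound. Our exponent arises from two applications of Proposition~\ref{prop:count}, each of which allows one vertex of $Z$ to pay for all tokens present at a stage. A finer count would improve the bound directly.

A second direction concerns Kelly-width \cite{HK08}, which is defined by the monotone version of the inert game. Theorem~\ref{thm:main} bounds the DAG-width in terms of $\icn(G)$, but it does not bound the Kelly-width. For that, one would need a version of Theorem~\ref{thm:order} in which the exit set of $B$ consists only of vertices larger than $\max H$. We do not know whether such an order exists.

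\end{document}
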